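\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}

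\title[Stability spaces of irregular varieties]{Contractibility and non-asphericity of stability spaces of irregular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the space of Bridgeland stability conditions is contractible for every smooth projective variety with finite Albanese morphism, in every dimension. More generally, if the Albanese morphism has only finitely many fibers of positive dimension, then this space is homotopy equivalent to a union of components of the stability space of the fibers. We deduce that the double suspension of every finite CW complex is a homotopy retract of the stability space of a smooth projective threefold with ample canonical bundle.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Stability spaces and the contractibility problem}

The stability conditions on a triangulated category form a complex manifold, with local coordinates given by the central charge \cite{Bri07}. The main questions about this manifold are global. The best known one asks whether it, or each of its components, is contractible; see \cite[Remark~3.4]{Bri09}.

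Let $X$ be a connected smooth projective variety over $\C$, and let $\Lambda$ be its numerical Grothendieck group. We write $\Stab(X)$ for the space of stability conditions on $D^b(X)$ that have the support property with respect to $\Lambda$. A stability condition is \emph{geometric} if all skyscraper sheaves are stable of the same phase. It is now known that $\Stab(X)$ always contains a geometric stability condition. The construction is due to Li \cite{Li26} and was extended in \cite[Theorem~1.1]{LLL26}, and the support property for the full lattice $\Lambda$ was proved by Cheng \cite{Che26}.

Contractibility holds for curves \cite{Oka06,Mac07}, and for the distinguished components of $\PP^2$ \cite{Li17} and of K3 surfaces of Picard rank one \cite{BB17}. Fu, Li and Zhao \cite{FLZ22} proved that all stability conditions are geometric when the Albanese morphism is finite. They obtained contractibility for irregular surfaces and abelian threefolds of Picard rank one. The case of arbitrary surfaces with finite Albanese morphism follows from \cite{Del25,Rek24}, and a product of three elliptic curves is studied in \cite{HS24}. These proofs rest on an explicit description of the space.

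In the other direction, Chen, Huang, Qiu and Yu \cite{CHQY26a,CHQY26b} found non-aspherical components for categories attached to quadratic differentials. For smooth projective varieties, Nordskova \cite{Nor26} and Ouchi--Yoshida \cite{OY26} showed that $\Stab(X)$ can have infinitely many components. In the examples of \cite{OY26}, even the geometric locus can be disconnected.

Our first result solves the contractibility problem for the whole class of varieties considered in \cite{FLZ22}.

\begin{theorem}\label{thm:finite}
If the Albanese morphism of $X$ is finite, then $\Stab(X)$ is contractible, and in particular connected. Moreover, a point of $\Stab(X)$ is determined by its central charge and the phase of a skyscraper sheaf.
\end{theorem}

There is no restriction on the dimension or the Picard rank. The theorem applies to every smooth subvariety of an abelian variety, and to every smooth finite cover of a subvariety, ramified or not.

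\subsection{Albanese fibers and non-asphericity}

Theorem~\ref{thm:finite} is a special case of a description of the homotopy type of $\Stab(X)$. Let $f\colon X\to A$ be a morphism to an abelian variety. Let $\cD_f\subset D^b(X)$ be the subcategory of complexes supported on finitely many fibers, and let $\Lambda_f\subset\Lambda$ be the lattice generated by their classes. Denote by $\Stab(\cD_f)$ the stability space of $\cD_f$ with respect to $\Lambda_f$. The argument of \cite{FLZ22} shows that every stability condition on $X$ restricts to $\cD_f$; see Lemma~\ref{lem:restrict}. This gives a map
\[
 r\colon \Stab(X)\longrightarrow\Stab(\cD_f).
\]

\begin{theorem}\label{thm:main}
Assume that $f$ has only finitely many fibers of positive dimension. Then the image of $r$ is a union of connected components of $\Stab(\cD_f)$, and $r$ is a homotopy equivalence onto its image.
\end{theorem}

The hypothesis holds, for example, for every surface of maximal Albanese dimension. The fibers themselves may have any dimension and any singularities.

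The category $\cD_f$ is the orthogonal direct sum of the categories supported on the individual fibers. These summands interact only through the linear relations among their classes in $\Lambda$. On a threefold there is great freedom in prescribing such relations, and contractibility then fails in a strong sense.

For a simplicial complex $K$ with vertex set $\{1,\ldots,m\}$, consider the \emph{real moment-angle complex}
\[
 \cR_K=\bigl\{x\in[-1,1]^m : \{i:|x_i|<1\}\in K\bigr\}.
\]
A space $Y$ is a \emph{homotopy retract} of $M$ if there are maps $Y\to M\to Y$ whose composite is homotopic to the identity.

\begin{theorem}\label{thm:universal}
For every $K$ there is a smooth projective threefold $X$ with the following properties.
\begin{enumerate}
\item The canonical bundle of $X$ is ample, and the Albanese morphism contracts only finitely many disjoint smooth curves.
\item All geometric stability conditions lie in one component $\Stab^\dagger(X)$.
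\item The space $\cR_K$ is a homotopy retract of $\Stab^\dagger(X)$.
\end{enumerate}
For every finite CW complex $Y$, one can choose $X$ so that the double suspension $\Sigma^2Y$ is a homotopy retract of $\Stab^\dagger(X)$.
\end{theorem}

Thus every finite sequence of finitely generated abelian groups occurs as direct summands of the integral homology groups $H_3,H_4,\ldots$ of some $\Stab^\dagger(X)$. If $K$ is the boundary of a $k$-simplex with $k\ge1$, then $\cR_K=S^k$, so $\pi_k(\Stab^\dagger(X))\ne0$. In particular, the component need not be simply connected and need not be a $K(\pi,1)$.

\subsection{Proof strategy and the large-volume flow}

We never describe $\Stab(X)$ explicitly. Let $H$ be the pullback of an ample class on $A$. We show that the linear flow $Z\mapsto Z\circ e^{-itH}$ on central charges lifts to a flow $\sigma\mapsto\sigma_t$ on $\Stab(X)$, defined for all $t\ge0$. The central point is the formula
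\begin{equation}\label{eq:limit}
 \lim_{t\to\infty}d(\sigma_t,\tau_t)=d(r\sigma,r\tau),
\end{equation}
where $d$ is the distance between slicings. It holds even if $\sigma$ and $\tau$ are not known to lie in the same component. Its proof combines a maximum principle for $d$ with a resolution of the diagonal. Theorem~\ref{thm:main} follows from \eqref{eq:limit} and the deformation theorem. For Theorem~\ref{thm:universal}, we build a threefold in which each non-face of $K$ gives an elliptic curve homologous to a sum of rational curves. The elliptic curve prevents the corresponding walls from being crossed simultaneously.

Several ingredients come from earlier work. Invariance under $\Pic^0$ is due to Polishchuk \cite{Pol07}, and its use to control supports is due to Fu--Li--Zhao. Rational twists by means of isogenies appear in \cite{BMS16,FLZ22}, and our continuity estimate for them follows the one for cohomological rank functions \cite{BPS20,JP20}. Monotonicity of phases under twisting is the Bayer property used in \cite{Li26}. Lemma~\ref{lem:test} adapts a stabilization argument of Abramovich--Polishchuk \cite{AP06}. The passage from linear relations to non-realizable sign vectors is in the spirit of \cite[Appendix~A]{CHQY26a}.

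Section~\ref{sec:distance} collects preliminaries and proves the maximum principle. Section~\ref{sec:flow} constructs the flow. In Section~\ref{sec:fibers} we prove \eqref{eq:limit} and deduce Theorems~\ref{thm:main} and~\ref{thm:finite}. Section~\ref{sec:threefolds} proves Theorem~\ref{thm:universal}.

\section{Distances and the maximum principle}\label{sec:distance}

Let $\cD$ be a triangulated category, and let $v\colon K(\cD)\to\Lambda$ be a homomorphism to a normed lattice of finite rank. A stability condition $\sigma=(Z,\cP)$ is required to satisfy $\|v(E)\|\le C|Z(E)|$ for all semistable $E$. The \emph{support constant} $C$ can be chosen locally uniformly in $\sigma$. We write $\phi^\pm_\sigma(E)$ for the extreme Harder--Narasimhan (HN) phases, and $E^{>\theta}\to E\to E^{\le\theta}$ for the truncation triangle. For $W\colon\Lambda\to\C$, put
\[
 \|W\|_\sigma=\sup\{|W(E)|/|Z(E)| : E\text{ is $\sigma$-semistable}\}.
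\]
For two stability conditions, put
\[
 \delta(\sigma,\tau)=\sup\{\phi_\sigma(F)-\phi_\tau(G)\},
\]
where $F$ is $\sigma$-semistable, $G$ is $\tau$-semistable, and $\Hom(F,G)\ne0$. Then $\delta(\sigma,\tau)\le c$ if and only if
\[
 \cP_\sigma(>\theta+c)\subset\cP_\tau(>\theta)\qquad\text{for all }\theta\in\R.
\]
This is equivalent to $\phi^-_\sigma\le\phi^-_\tau+c$, and also to $\phi^+_\sigma\le\phi^+_\tau+c$. Hence $\delta$ satisfies the triangle inequality, and
\[
 d(\sigma,\tau)=\max\{\delta(\sigma,\tau),\delta(\tau,\sigma)\}\in[0,\infty]
\]
is Bridgeland's distance between the slicings.

We use the deformation theorem in the following form; see \cite[Lemma~6.4 and Theorem~7.1]{Bri07} and \cite[Section~4]{Bri08}.

\begin{theorem}[Bridgeland]\label{thm:deform}
If $0<\epsilon<1/8$ and $\|W-Z\|_\sigma<\sin\pi\epsilon$, then there is a stability condition $\tau$ with central charge $W$ and $d(\sigma,\tau)<\epsilon$. It depends continuously on $W$. Two stability conditions with the same central charge and distance less than $1$ are equal.
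\end{theorem}

\begin{lemma}\label{lem:finite}
Let $\sigma_j\to\sigma$, and let $F_j$ be $\sigma_j$-semistable. Assume that the classes $v(F_j)$ are bounded and that the phases converge to $\phi$. Then $F_j\in\cP_\sigma(\phi)$ for large $j$. In particular, stability of a given object is an open condition.
\end{lemma}

\begin{proof}
The phases of the HN factors of $F_j$ for $\sigma$ tend to $\phi$, so their masses are bounded. Their classes therefore lie in a finite set, and their phases lie in a discrete set. Hence these phases equal $\phi$ for large $j$.

If $F$ is $\sigma$-stable of phase $\phi$, the first assertion applies to the $\sigma_j$-stable factors of $F$. For large $j$ they all lie in $\cP_\sigma(\phi)$, so there is only one.
\end{proof}

If $E$ has HN factors $E_i$ of phases $\phi_i$, its \emph{weighted mass} is
\[
 m_{\sigma,\lambda}(E)=\sum_i|Z(E_i)|e^{\lambda\phi_i},\qquad\lambda\in\R.
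\]
We write $m_\sigma=m_{\sigma,0}$. By \cite[Proposition~3.3]{Ike21}, every exact triangle $E'\to E\to E''$ satisfies
\[
 m_{\sigma,\lambda}(E)\le m_{\sigma,\lambda}(E')+m_{\sigma,\lambda}(E'').
\]
Along a compact path $\sigma(s)$, the ratio $m_{\sigma(s),\lambda}(E)/m_{\sigma(s'),\lambda}(E)$ tends to $1$ as $|s-s'|\to0$, uniformly in $E$. Indeed, subadditivity reduces this to semistable objects, for which it is immediate. The following estimate is standard; compare \cite{DHKK14}.

\begin{lemma}\label{lem:mass}
Let $Y$ be smooth and projective with an ample line bundle $L$, and let $\Phi\colon D^b(Y)\to\cD$ be exact. There are integers $b_1,\ldots,b_l$ such that
\[
 m_{\sigma,\lambda}(\Phi N)\le C\sum_{i,j}h^i(Y,N\otimes L^{-b_j})
\]
for all coherent sheaves $N$. The constant $C$ is locally uniform in $\sigma$.
\end{lemma}

\begin{proof}
Resolve $\cO_\Delta$ by direct sums of bundles $L^{-b}\boxtimes L^{-b}$, and cut off the resolution after more than $2\dim Y$ steps. Then $\cO_\Delta$ is a direct summand of the resulting complex. Hence $N$ is a direct summand of an iterated extension of a fixed finite list of shifts of the objects $R\Gamma(N\otimes L^{-b_j})\otimes L^{-b_j}$. Apply $\Phi$ and use subadditivity.
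\end{proof}

\begin{proposition}\label{prop:subharmonic}
Let $z\mapsto\sigma(z)$ and $z\mapsto\tau(z)$ be holomorphic maps from a connected open subset of $\C$ to the stability space. If $u(z)=\delta(\sigma(z),\tau(z))$ is finite at one point, then $u$ is continuous and subharmonic.
\end{proposition}

\begin{proof}
Finiteness and continuity follow from the triangle inequality. Let $B=\{|z-z_0|\le\rho\}$ be a disk in the domain, and let $h$ be the harmonic extension of $u|_{\partial B}$. Suppose that $u>h$ somewhere in $B$.

Denote the central charges by $Z_z$ and $W_z$. Let $c>0$ be a lower bound for the masses of all objects that are semistable for some $\sigma(z)$ or $\tau(z)$ with $z\in B$. Consider triples $(z,F,G)$ such that $z\in B$, the object $F$ is $\sigma(z)$-semistable, the object $G$ is $\tau(z)$-semistable, and $\Hom(F,G)\ne0$. Put
\[
 \Psi=\phi_{\sigma(z)}(F)-\phi_{\tau(z)}(G)-h(z)
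 -\epsilon\log\frac{|Z_z(F)|\,|W_z(G)|}{c^2}+\epsilon\bigl(|z-z_0|^2-\rho^2\bigr).
\]
Then $\Psi\le u-h$. For small $\epsilon>0$, the function $\Psi$ takes a positive value.

Take a maximizing sequence $(z_j,F_j,G_j)$. The logarithmic term is bounded along it, so the classes of $F_j$ and $G_j$ are bounded. After shifting both objects by the same amount, their phases are bounded as well. Pass to a subsequence on which the classes are constant, the phases converge, and $z_j\to z_*$. By Lemma~\ref{lem:finite}, the triple $(z_*,F_j,G_j)$ is admissible and attains the supremum for large $j$. Call it $(z_*,F,G)$.

The point $z_*$ is interior, because $\Psi\le0$ over $\partial B$. Both objects are stable. Otherwise we could replace them by Jordan--H\"older factors with a nonzero map between them, which would increase $\Psi$. Hence $F$ and $G$ remain stable near $z_*$. There $\Psi(z,F,G)$ is the sum of a harmonic function and $\epsilon|z-z_0|^2$. Such a function has no local maximum, a contradiction.
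\end{proof}

\section{The large-volume flow}\label{sec:flow}

In this section $f\colon X\to A$ is any morphism to an abelian variety of dimension $g\ge1$. Fix a symmetric very ample line bundle $L$ on $A$. For a vector bundle $V$ on $A$, we abbreviate $E\otimes f^*V$ to $E\otimes V$, and we put $E(N)=E\otimes L^N$. Let $H$ be the nilpotent operator on $\Lambda_\Q$ given by multiplication by $f^*c_1(L)$.

By Polishchuk's theorem \cite[Corollary~3.5.2]{Pol07}, every point of $\Stab(X)$ is fixed by tensoring with any line bundle in $\Pic^0(A)$. We use this throughout.

\begin{proposition}\label{prop:flow}
The semigroup $\{z\in\C:\im z\le0\}$ acts continuously on $\Stab(X)$ by injective maps $\sigma\mapsto\sigma^z$, where $\sigma^z$ has central charge $Z\circ e^{zH}$. Writing $\sigma_t=\sigma^{-it}$ for $t\ge0$, we have the following.
\begin{enumerate}
\item For $N\in\Z$, an object $E$ lies in $\cP_{\sigma^N}(\phi)$ if and only if $E(N)\in\cP_\sigma(\phi)$.
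\item If $E\in\cP_\sigma(>\theta)$ and $N\ge0$, then $E(N)\in\cP_\sigma(>\theta)$.
\item For fixed $z$, we have $d(\sigma_t,(\sigma_t)^z)\to0$ as $t\to\infty$.
\item For all $\sigma,\tau$ and $t\ge0$, we have $\delta(\sigma_t,\tau_t)\le\delta(\sigma,\tau)$.
\end{enumerate}
\end{proposition}

We first treat rational $z$. For $q\in\Q$, let $\mathcal V_q$ be the class of nonzero vector bundles $V$ on $A$ such that, for some $k\ge1$, the bundle $[k]^*V$ is a direct sum of line bundles of numerical class $k^2q\,c_1(L)$. These bundles are semi-homogeneous in the sense of \cite{Muk78}. We have
\[
 [k]_*L^a\in\mathcal V_{a/k^2},\qquad
 \mathcal V_q\otimes\mathcal V_{q'}\subset\mathcal V_{q+q'},\qquad
 \mathcal V_q^\vee=\mathcal V_{-q}.
\]
Tensoring with $V\in\mathcal V_q$ acts on $\Lambda_\Q$ as $(\rk V)e^{qH}$. Every $V\in\mathcal V_0$ is a direct sum of line bundles in $\Pic^0(A)$, because it is a summand of $[k]_*[k]^*V$. Hence tensoring with a bundle in $\mathcal V_0$ preserves each $\cP(\phi)$.

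\begin{lemma}\label{lem:rational}
For $V\in\mathcal V_q$, put $\cP^q(\phi)=\{E:E\otimes V\in\cP(\phi)\}$. Then $\sigma^q=(Z\circ e^{qH},\cP^q)$ is a stability condition independent of $V$. This defines an action of $\Q$ on $\Stab(X)$ by homeomorphisms preserving $\delta$.
\end{lemma}

\begin{proof}
The trivial bundle is a summand of $V\otimes V^\vee$. If $V'\in\mathcal V_q$, then $E\otimes V'$ is a summand of $(E\otimes V)\otimes(V^\vee\otimes V')$. This gives independence of $V$. The functor $-\otimes V$ is faithful, which gives the required vanishing of morphisms.

Let $F_i$ be the HN factors of $E\otimes V$, with phases $\phi_i$. Then $E\otimes V\otimes V^\vee$ has a filtration with factors $F_i\otimes V^\vee\in\cP^q(\phi_i)$. The idempotent defining its summand $E$ induces unique, hence idempotent, endomorphisms of the steps of this filtration. They split in $D^b(X)$, and their images form an HN filtration of $E$. The support property and the group law are clear. Finally,
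\[
 \phi^\pm_{\sigma^q}(E)=\phi^\pm_\sigma(E\otimes V),\qquad
 m_{\sigma^q,\lambda}(E)=m_{\sigma,\lambda}(E\otimes V)/\rk V.
\]
The first formula gives $\delta(\sigma^q,\tau^q)\le\delta(\sigma,\tau)$. Equality follows by applying this to $-q$.
\end{proof}

\begin{lemma}\label{lem:real}
The action of $\Q$ extends to a continuous action of $\R$, such that $\sigma^s$ has central charge $Z\circ e^{sH}$.
\end{lemma}

\begin{proof}
Fix $E\ne0$ and $\lambda$. We first show that $q\mapsto m_{\sigma^q,\lambda}(E)$ is Lipschitz on $\Q\cap[-1,1]$, locally uniformly in $\sigma$. Fix $D\in|L|$ and consider
\[
 0\to[k]_*L^a\to[k]_*L^{a+1}\to[k]_*(L^{a+1}|_D)\to0,\qquad |a|\le k^2.
\]
For fixed $b$, the cohomology groups of the last term twisted by $L^{-b}$ are $H^i(D,L^{a+1-k^2b})$. They have dimension $O(k^{2g-2})$. Apply Lemma~\ref{lem:mass} to the functor $E\otimes \mathbf Lf^*(-)$, and divide by the rank $k^{2g}$. We find that $m_{\sigma^q,\lambda}(E)$ changes by $O(k^{-2})$ when $q=a/k^2$ changes by $k^{-2}$. Any two rational numbers have a common denominator of the form $k^2$, so the Lipschitz bound follows.

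Let $\sigma(s)$, for $|s|\le\epsilon\le1$, be the continuous lift of $Z\circ e^{sH}$ with $\sigma(0)=\sigma$. For rational $|q|\le\epsilon$, put $\rho_q=\sigma(-q)^q$. All $\rho_q$ have central charge $Z$, and they have a common support constant. By the Lipschitz bound and the uniform continuity of mass along $\sigma(s)$, the function
\[
 M_\lambda(q)=m_{\rho_q,\lambda}(E)
\]
is uniformly continuous on $\Q\cap[-\epsilon,\epsilon]$. In particular, it is bounded.

The bound on $M_0$ shows that the HN factors of $E$ for $\rho_q$ are bounded in number, and that their classes lie in a finite set. The bounds on $M_{\pm1}$ then show that their phases are bounded. A class determines its phase modulo $2$, so each $M_\lambda$ takes finitely many values. Being uniformly continuous, it is constant. Letting $\lambda\to\pm\infty$, we get $\phi^\pm_{\rho_q}(E)=\phi^\pm_\sigma(E)$ for every $E$. Thus $\rho_q=\sigma$, that is, $\sigma(-q)=\sigma^{-q}$.

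The images of the path $\sigma(s)$ under the action of $\Q$ therefore glue to a lift of $Z\circ e^{sH}$ defined for all real $s$. So the pullback to $\Stab(X)$ of the vector field $Z\mapsto Z\circ H$ is complete, and its flow is the required action.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
Assertion (1) holds by construction. We claim that
\begin{equation}\label{eq:positive}
 \im\frac{Z(HE)}{Z(E)}\ge0\qquad\text{for every $\sigma$ and every $\sigma$-stable }E.
\end{equation}
Take $q=1/k^2$ with $k$ large, so that $E$ is $\sigma^q$-stable. The bundle $V=[k]_*L$ has a section that does not vanish at a given point of $f(\Supp E)$. This section gives a nonzero map $E\to E\otimes V$ between $\sigma$-semistable objects. Hence $\phi_\sigma(E)\le\phi_{\sigma^q}(E)$. Differentiating at $q=0$ gives \eqref{eq:positive}.

By \eqref{eq:positive}, the phase of an object is nondecreasing along the real flow while the object remains stable. Fix $E$ and $s_0$, and apply this to the stable factors of $E$ for $\sigma^{s_0}$. We get $\phi^-_{\sigma^s}(E)\ge\phi^-_{\sigma^{s_0}}(E)$ for $s$ slightly larger than $s_0$. By continuity, $\phi^-_{\sigma^s}(E)$ is nondecreasing in $s$. This proves (2).

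Next let $\sigma_t$ be the lift of $Z_t=Z\circ e^{-itH}$, on its maximal interval $[0,T)$. While $E$ is $\sigma_t$-stable, we have
\[
 \frac{d}{dt}\log|Z_t(E)|=\im\frac{Z_t(HE)}{Z_t(E)}\ge0.
\]
For arbitrary $E$, let $E_i$ be its stable factors for $\sigma_{t_0}$. If $t$ is slightly smaller than $t_0$, then
\[
 m_{\sigma_t}(E)\le\sum_i|Z_t(E_i)|\le m_{\sigma_{t_0}}(E).
\]
So $m_{\sigma_t}(E)$ is nondecreasing in $t$. It follows that a support constant for $\sigma$ is a support constant for every $\sigma_t$. By Theorem~\ref{thm:deform}, we conclude that $T=\infty$.

The two flows commute by uniqueness of lifts, and we put $\sigma^{s-it}=(\sigma^s)_t$. This is a continuous action by injective maps. It is holomorphic in $z$ for $\im z<0$, since its central charge is.

For (3), let $E$ be $\sigma_t$-semistable. The function $p(y)=Z_t(e^{iyH}E)=Z_{t-y}(E)$ is a polynomial of degree at most $\dim X$. For $0\le y\le t$, it satisfies
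\[
 |p(y)|\le m_{\sigma_{t-y}}(E)\le m_{\sigma_t}(E)=|Z_t(E)|.
\]
All norms on polynomials of bounded degree are equivalent, so $\|Z_t\circ H^j\|_{\sigma_t}\le Ct^{-j}$. Hence $\|Z_t\circ e^{zH}-Z_t\|_{\sigma_t}\to0$, uniformly for bounded $z$. Theorem~\ref{thm:deform} and uniqueness of lifts give (3).

For (4), we may assume that $\delta(\sigma,\tau)$ is finite. The function $\delta(\sigma^z,\tau^z)$ is subharmonic by Proposition~\ref{prop:subharmonic}. It is independent of $\re z$ by Lemma~\ref{lem:rational} and continuity. Hence $u(t)=\delta(\sigma_t,\tau_t)$ is convex. By (3) with $z=-i$, we have $u(t+1)-u(t)\to0$. A convex function with this property is nonincreasing.
\end{proof}

\section{From the variety to its fibers}\label{sec:fibers}

We now assume that $f$ has only finitely many fibers of positive dimension. If $f$ is constant, then $r$ is the identity, so we assume that $f$ is nonconstant. Let $\Xi\subset A$ be the finite set of points with positive-dimensional fiber, and put
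\[
 X^\circ=X\setminus f^{-1}(\Xi),\qquad n=\dim X.
\]
Then $X^\circ\to A\setminus\Xi$ is finite. The category $\cD_f$ is the orthogonal direct sum of the categories $\cD_F$ of complexes supported on $F$, where $F$ runs over the connected components of the fibers. Every stability condition on $\cD_f$ is compatible with this decomposition.

\begin{lemma}[cf.\ {\cite[Section~2]{FLZ22}}]\label{lem:restrict}
\leavevmode
\begin{enumerate}
\item An object $E$ lies in $\cD_f$ if and only if $E\otimes P\cong E$ for all $P\in\Pic^0(A)$. Every $\sigma\in\Stab(X)$ restricts to a stability condition $r\sigma$ on $\cD_f$.
\item If $F$ is a point, then for any stability condition on $\cD_F$, all nonzero sheaves in $\cD_F$ are semistable of the same phase.
\item For $\sigma\in\Stab(X)$, the phase of $\cO_x$ is independent of $x\in X^\circ$. We denote it by $\phi_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
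(1) Objects of $\cD_f$ are invariant because $P$ is locally trivial on $A$. Conversely, suppose that $E$ is invariant. Then so is $Rf_*(E\otimes B)$ for every line bundle $B$ on $X$. An invariant complex on $A$ has finite support \cite[Lemma~2.12]{FLZ22}. For sufficiently ample $B$, this support is $f(\Supp E)$. The second assertion follows because the HN factors of an invariant object are invariant.

(2) Any two nonzero sheaves supported at $F$ admit nonzero maps in both directions. A semistable object has no negative self-extensions, so it is a shifted sheaf. Moreover, all semistable sheaves have the same phase $\phi$. Thus the heart $\cP((\phi-1,\phi])$ equals $\cP(\phi)$ and is contained in the standard heart. Nested hearts are equal.

(3) Let $C$ be the normalization of an irreducible curve through $x,y\in X^\circ$, and choose preimages of these points, again denoted by $x,y$. By Lemma~\ref{lem:mass}, the pushforwards to $X$ of the line bundles $\cO_C(kx-ky)$ have bounded mass $m_{\sigma,1}$. The bundle $\cO_C(kx)$ contains $\cO_C$ with a quotient of length $k$ at $x$. It also contains $\cO_C(kx-ky)$ with a quotient of length $k$ at $y$. By subadditivity, the masses of these two quotients differ by a bounded amount. Hence $k\bigl(e^{\phi_\sigma(\cO_x)}-e^{\phi_\sigma(\cO_y)}\bigr)$ is bounded as $k\to\infty$.
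\end{proof}

Since $H$ vanishes on $\Lambda_f$, the path $r\sigma_t$ has constant central charge. Therefore $r\sigma_t=r\sigma$. We next use $\sigma$ itself to produce two test objects.

\begin{lemma}\label{lem:test}
Let $\sigma\in\Stab(X)$ and $\theta<\phi_\sigma<\eta$. There are objects $G,G'\in D^b(X)$, both restricting to line bundles on $X^\circ$, such that $G\in\cP(>\theta)$ and
\[
 H^j(X,G'\otimes E)=0\qquad\text{for all }j>0\text{ and }E\in\cP(>\eta-1).
\]
\end{lemma}

\begin{proof}
We first construct $G$. We may increase $\theta$ slightly, rotate $\sigma$, and then perturb it. So we may assume that $\theta=0<\phi_\sigma$ and $Z(\Lambda)\subset\Q+i\Q$. The heart $\mathcal A=\cP((0,1])$ is then Noetherian \cite[Proposition~5.0.1]{AP06}.

We claim that for every coherent sheaf $M$ and all large $a$, the object
\[
 Q_a=M(a)^{\le0}
\]
is supported over $\Xi\cap f(\Supp M)$. Taking $M=\cO_X$ and $G=\cO_X(a)^{>0}$ then gives the first object.

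We argue by induction on $\dim f(\Supp M)$. In dimension zero, the claim follows from Lemma~\ref{lem:restrict}. Otherwise, choose a general section $u\in H^0(A,L)$. Its divisor avoids $\Xi$, and it gives exact sequences
\[
 0\to M(a)\xrightarrow{\,u\,}M(a+1)\to M'(a+1)\to0.
\]
By induction, $M'(a)\in\cP(>0)$ for large $a$. The map $H^i_{\mathcal A}(M(a))\to H^i_{\mathcal A}(M(a+1))$ is then surjective for $i=1$ and bijective for $i\ge2$. Since $\mathcal A$ is Noetherian, $u$ induces an isomorphism $Q_a\to Q_{a+1}$ for large $a$. Fix such an $a$.

Let $P\in\Pic^0(A)$, let $u_1\in H^0(L\otimes P)$, and let $u_2\in H^0(L\otimes P^{-1})$. The map induced by $u_1u_2$ factors as
\[
 Q_a\longrightarrow Q_{a+1}\otimes P\longrightarrow Q_{a+2}.
\]
The sections of $L^2$ that induce an isomorphism $Q_a\to Q_{a+2}$ form an open set containing $u^2$. The spaces $H^0(L\otimes P^{\pm1})$ form vector bundles over $\Pic^0(A)$. So for $P$ near the origin, we can choose $u_1u_2$ in this open set. Then $Q_a$ is a summand of $Q_{a+1}\otimes P\cong Q_a\otimes P$. By the Krull--Schmidt theorem, $Q_a\cong Q_a\otimes P$. Such $P$ generate $\Pic^0(A)$, and hence $Q_a\in\cD_f$.

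Let $Q'\in\cD_F$ be a nonzero summand of $Q_a$. Then
\[
 \Hom(M(a),Q')=\Hom(Q_a,Q')\ne0,
\]
so $F$ meets $\Supp M$. Suppose that $F$ is a point of $X^\circ$. Since $Q'\in\cP(\le0)$ and $\phi_\sigma>0$, the cohomology sheaves of $Q'$ lie in positive degrees. Then $Q'$ receives no nonzero map from a sheaf, a contradiction. This proves the claim.

To construct $G'$, put $\mathbb D=R\mathcal Hom(-,\omega_X)[n]$. The slicing $\phi\mapsto\mathbb D\cP(-\phi)$ and the central charge $\overline{Z\circ\mathbb D}$ define a point of $\Stab(X)$. For it, the points of $X^\circ$ have phase $-\phi_\sigma$. The first part gives an object $G'$, restricting to a line bundle on $X^\circ$, with $\mathbb DG'\in\cP(<\eta)$. By Serre duality,
\[
 H^j(X,G'\otimes E)^*=\Hom(E,\mathbb DG'[-j]).
\]
This vanishes for $j>0$ and $E\in\cP(>\eta-1)$.
\end{proof}

\begin{proposition}\label{prop:cofinal}
Let $\sigma,\tau\in\Stab(X)$, let $c>\delta(r\sigma,r\tau)$, and let $\theta\in\R$. There is an integer $N$ such that $E(N)\in\cP_\tau(>\theta)$ for all $E\in\cP_\sigma(>\theta+c)$.
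\end{proposition}

\begin{proof}
After changing $\theta$ by an integer, we may assume that $\theta<\phi_\tau\le\theta+1$. Since $c>\phi_\sigma-\phi_\tau$, we have $\theta+c+1>\phi_\sigma$. Choose $G\in\cP_\tau(>\theta)$ by Lemma~\ref{lem:test} applied to $\tau$. Choose $G'$ by the same lemma applied to $\sigma$, with $\eta=\theta+c+1$.

We construct complexes $\cK_0=\cO_\Delta\to\cK_1\to\cK_2\to\cdots$ on $X\times X$, such that $\cK_j|_{X^\circ\times X^\circ}$ has cohomology only in degrees at most $-j$. Given $\cK_j$, put
\[
 N_j=R(f\times f)_*R\mathcal Hom(G'\boxtimes G,\cK_j).
\]
For large $a_j$, Serre's theorems show that
\[
 V_j=\Hom\bigl(G'(-a_j)\boxtimes G(-a_j)[j],\cK_j\bigr)
\]
is the space of sections of $\mathcal H^{-j}(N_j)\otimes(L^{a_j}\boxtimes L^{a_j})$, and that it generates this sheaf. On $X^\circ\times X^\circ$, the map $f\times f$ is finite and $G'\boxtimes G$ is a line bundle. Hence the evaluation map
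\[
 V_j\otimes\bigl(G'(-a_j)\boxtimes G(-a_j)\bigr)[j]\longrightarrow\cK_j
\]
is surjective on $\mathcal H^{-j}$ there. Let $\cK_{j+1}$ be its cone.

Coherent sheaves on $X^\circ\times X^\circ$ have no $\Ext$ groups in degrees above $2n$. So $\cO_\Delta\to\cK_{2n+1}$ vanishes on $X^\circ\times X^\circ$. This open set contains the support of $\cO_\Delta|_{X\times X^\circ}$, so the map also vanishes on $X\times X^\circ$.

Put $a=\max_{j\le2n}a_j$ and $N=2a$. Twist all kernels by $L^a\boxtimes L^a$, and apply the integral functors from the first factor to the second. For $E\in\cP_\sigma(>\theta+c)$, we obtain a triangle
\[
 E''\longrightarrow E(N)\xrightarrow{\,\beta\,}E',\qquad \beta|_{X^\circ}=0.
\]
Here $E''$ is an iterated extension of the objects
\[
 V_j\otimes R\Gamma\bigl(X,G'\otimes E(a-a_j)\bigr)\otimes G(a-a_j)[j],\qquad 0\le j\le 2n.
\]
By Proposition~\ref{prop:flow}\,(2) and the choice of $G$ and $G'$, they all lie in $\cP_\tau(>\theta)$.

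Now let $\alpha\colon E(N)\to Q$ be a map to an object $Q\in\cP_\tau(\le\theta)$. It vanishes on $E''$, so it factors through $\beta$. Hence $\alpha|_{X^\circ}=0$. The category $D^b(X^\circ)$ is the Verdier quotient of $D^b(X)$ by the complexes supported over $\Xi$; see \cite[Lemma~2.2]{Orl11}. Therefore $\alpha$ factors through some $T\in\cD_f$.

Since $E(N)\in\cP_\sigma(>\theta+c)$, the map $E(N)\to T$ factors through the $\sigma$-truncation $T^{>\theta+c}$. This truncation lies in $\cD_f$, and hence in $\cP_\tau(>\theta)$ by the choice of $c$. So $\alpha=0$, which proves that $E(N)\in\cP_\tau(>\theta)$.
\end{proof}

\begin{proposition}\label{prop:limit}
Formula \eqref{eq:limit} holds for all $\sigma,\tau\in\Stab(X)$.
\end{proposition}

\begin{proof}
We have $d(\sigma_t,\tau_t)\ge d(r\sigma_t,r\tau_t)=d(r\sigma,r\tau)$. For the reverse inequality, fix $c>\delta(r\sigma,r\tau)$ and $k\ge1$. Apply Proposition~\ref{prop:cofinal} to the finitely many values $\theta\in\frac1k\Z$ modulo $\Z$. By Proposition~\ref{prop:flow}\,(2), one integer $N$ works for all of them. Thus $\delta(\sigma,\tau^N)\le c+1/k$. Parts (4) and (3) of the same proposition give
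\[
 \delta(\sigma_t,\tau_t)\le\delta\bigl(\sigma_t,(\tau^N)_t\bigr)+d\bigl((\tau_t)^N,\tau_t\bigr)\le c+\frac1k+o(1).
\]
Let $k\to\infty$ and $c\to\delta(r\sigma,r\tau)$, and then interchange $\sigma$ and $\tau$.
\end{proof}

The next lemma says that, at large volume, the size of the permitted deformations depends only on the fibers. For $U\colon\Lambda\to\C$, write $U_t=U\circ e^{-itH}$.

\begin{lemma}\label{lem:norm}
For every $\sigma$ and $U$, we have
\[
 \limsup_{t\to\infty}\|U_t\|_{\sigma_t}\le2\,\|U|_{\Lambda_f}\|_{r\sigma}.
\]
\end{lemma}

\begin{proof}
By homogeneity, we may assume that $\|U\|_\sigma<\sin(\pi/10)$. Choose $\epsilon\le1/10$ with $\|U|_{\Lambda_f}\|_{r\sigma}<\sin\pi\epsilon$. For $\zeta\in\{\pm1,\pm i\}$, let $\tau(\zeta)$ be the deformation of $\sigma$ with central charge $Z+\zeta U$. Theorem~\ref{thm:deform}, applied to $\cD_f$, gives $d(r\sigma,r\tau(\zeta))<\epsilon$. By Proposition~\ref{prop:limit}, we have $d(\sigma_t,\tau(\zeta)_t)<\epsilon$ for large $t$.

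Let $E$ be $\sigma_t$-semistable and put $w=U_t(E)/Z_t(E)$. Then $|\arg(1+\zeta w)|<\pi\epsilon$ for the four values of $\zeta$. The values $\pm1$ give
\[
 |\im w|<(1\pm\re w)\tan\pi\epsilon,
\]
and hence $|\im w|<\tan\pi\epsilon$. The values $\pm i$ give the same bound for $\re w$. Thus $|w|<\sqrt2\tan\pi\epsilon<2\sin\pi\epsilon$. Take the infimum over $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the affine bundle
\[
 \mathcal E=\{(s,W)\in\Stab(\cD_f)\times\Hom(\Lambda,\C):W|_{\Lambda_f}=Z_s\}
\]
over $\Stab(\cD_f)$. The map $\sigma\mapsto(r\sigma,Z_\sigma)$ from $\Stab(X)$ to $\mathcal E$ is a local homeomorphism, since the central charge is a local coordinate on both sides.

This map is injective. Indeed, if $\sigma$ and $\tau$ have the same image, then $\sigma_t$ and $\tau_t$ have the same central charge. By Proposition~\ref{prop:limit}, their distance is less than $1$ for large $t$. Hence $\sigma_t=\tau_t$, and so $\sigma=\tau$.

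We may thus regard $\Stab(X)$ as an open subset of $\mathcal E$. It is preserved by the flow $(s,W)\mapsto(s,W_t)$ for $t\ge0$. Let $\mathcal E'$ be the open set of points that eventually flow into $\Stab(X)$. Every compact subset of $\mathcal E'$ flows into $\Stab(X)$ in finite time. Therefore the inclusion $\Stab(X)\subset\mathcal E'$ is a weak homotopy equivalence.

Let $s=r\sigma$, and let $s'\in\Stab(\cD_f)$ satisfy
\begin{equation}\label{eq:near}
 d(s,s')<\tfrac12,\qquad \|Z_{s'}-Z_s\|_s<\tfrac12\sin(\pi/10).
\end{equation}
We claim that the entire fiber of $\mathcal E$ over $s'$ lies in $\mathcal E'$. Let $W$ extend $Z_{s'}$. By Lemma~\ref{lem:norm}, we have $\|W_t-Z_t\|_{\sigma_t}<\sin(\pi/10)$ for large $t$. So there is a stability condition $\tau$ with central charge $W_t$ and $d(\sigma_t,\tau)<1/10$. Then $r\tau$ and $s'$ have the same central charge and distance less than $1$. Hence $r\tau=s'$, which proves the claim.

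It follows that the image of $r$ is open, and that $\mathcal E'$ is the restriction of $\mathcal E$ to this image. The image is also closed. Indeed, if $s_j\to s'$ with $s_j$ in the image, then \eqref{eq:near} holds with $s=s_j$ for large $j$, because support constants are locally uniform. Thus $r$ is a weak homotopy equivalence onto a union of components. Both spaces are metrizable manifolds, so it is a homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We may assume that $\dim X>0$. Take $f$ to be the Albanese morphism. Then $X^\circ=X$, and $\Lambda_f$ is generated by the class of a point. By Lemma~\ref{lem:restrict}, the image of $r$ consists of stability conditions for which all sheaves of finite length have one common phase. These form a single component of $\Stab(\cD_f)$, isomorphic to $\C$, with the phase and the logarithm of the mass of a point as coordinates. Since $\Stab(X)$ is nonempty \cite{Li26,LLL26,Che26}, Theorem~\ref{thm:main} shows that it is contractible. The second assertion is the injectivity of $\Stab(X)\to\mathcal E$.
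\end{proof}

\section{The threefolds}\label{sec:threefolds}

Fix a simplicial complex $K$ with vertex set $\{1,\ldots,m\}$. Every non-face $I$ of $K$ has at least two elements.

\begin{proposition}\label{prop:construct}
There is a smooth projective threefold $X$ with ample canonical bundle such that the positive-dimensional connected components of its Albanese fibers are exactly the following curves:
\begin{enumerate}
\item smooth rational curves $\ell_1,\ldots,\ell_m$, which are numerically independent and satisfy $H^0(N_{\ell_i/X})=0$;
\item for each non-face $I$, a smooth elliptic curve $C_I$ homologous to $2\sum_{i\in I}\ell_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be an abelian variety of dimension $7$, and put $P=A\times(\PP^1)^m$. We choose the curves in distinct fibers of $P\to A$. Let $\ell_i$ be a line parallel to the $i$th factor. Let $C_I$ be a smooth elliptic curve that has degree $2$ over the factors in $I$ and is constant in the others. To obtain it, take a smooth curve of bidegree $(2,2)$ in two of the factors in $I$, and repeat one coordinate in the remaining factors in $I$. Denote the union of all these curves by $\Gamma$.

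Choose a sufficiently ample line bundle $\mathcal L$ on $P$. Then $\mathcal I_\Gamma\otimes\mathcal L$ is globally generated, any two points outside $\Gamma$ impose independent conditions on its sections, and $H^1(\mathcal I_\Gamma^2\otimes\mathcal L)=0$. Put $c=m+4=\dim P-3$, and let $X$ be the zero locus of $c$ general sections of $\mathcal I_\Gamma\otimes\mathcal L$.

The bundle $N^\vee_{\Gamma/P}\otimes\mathcal L$ is globally generated of rank $c+2$. General collections of at most $c$ sections become dependent in codimension at least $3$, and hence nowhere on $\Gamma$. Together with Bertini's theorem, this shows that $X$ and all the intermediate complete intersections are smooth. By the Lefschetz theorem, $H_j(X,\Z)\cong H_j(P,\Z)$ for $j\le2$. Thus $X$ is connected, $X\to A$ is its Albanese morphism, and the curves have the stated classes. The canonical bundle is ample by adjunction.

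The pairs of distinct points of $P\setminus\Gamma$ lying in one fiber form a variety of dimension $2m+7$. Each pair imposes $2c=2m+8$ conditions on the $c$ sections. Hence $X\setminus\Gamma\to A$ is injective, which gives the description of the fibers.

Finally, $N_{\ell_i/P}$ is trivial of rank $c+2$. A nonzero section of $N_{\ell_i/X}$ is therefore a constant vector annihilated by the differentials of all $c$ sections. Each such vector imposes $c\,h^0(\mathcal L|_{\ell_i})\ge2c$ conditions, and up to scale these vectors form a space of dimension $c+1<2c$. So $H^0(N_{\ell_i/X})=0$.
\end{proof}

Fix this threefold, with Albanese morphism $f$. Let $F$ be one of the contracted curves. The numerical class of an object of $\cD_F$ is determined by its multiplicity $\rk$ along $F$ and its Euler characteristic $\chi$. Let $\cM_F$ be the space of stability conditions on $\cD_F$ with central charge of the form
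\[
 Z=-\chi+w\cdot\rk,\qquad w\in\C.
\]
The map $w\colon\cM_F\to\C$ is a local homeomorphism. Put $y=\im w$. For $y>0$, slope stability on the heart of coherent sheaves gives a \emph{standard} stability condition. The standard conditions form a copy $U_F\subset\cM_F$ of the upper half-plane, which is open and closed in $\{y>0\}$.

\begin{lemma}\label{lem:elliptic}
If $F$ is elliptic, then $U_F$ is a connected component of $\cM_F$.
\end{lemma}

\begin{proof}
A boundary point of $U_F$ would have $w\in\R$. Semistability is a closed condition, so all semistable vector bundles on $F$ would be semistable at that point. Their slopes $\chi/\rk$ take all rational values. Letting the slope tend to $w$ contradicts the support property.
\end{proof}

\begin{lemma}\label{lem:rationalcurve}
Let $F=\ell_i$. There are continuous maps
\[
 [-1,1]\xrightarrow{\,\gamma_i\,}\cM_F\xrightarrow{\,\pi_i\,}[-1,1]
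\]
with the following properties.
\begin{enumerate}
\item We have $y\ge-1$ along $\gamma_i$, and $y>m$ at its endpoints. Moreover, $\gamma_i(-1)\in U_F$.
\item The map $\pi_i$ takes only the values $\pm1$ on $\{y\ge0\}$.
\item The composite $\pi_i\circ\gamma_i$ fixes $-1$ and $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S=\cO_F(-1)$ and $T=\cO_F$, so that $Z(S)=w$ and $Z(T)=w-1$. Since $H^0(N_{F/X})=0$, the local-to-global spectral sequence gives
\[
 \Ext^1_X(S,S)=0,\qquad \Hom(T,S)=\Ext^1_X(T,S)=0.
\]
The objects $S$ and $T$ generate $\cD_F$. Hence $S[1]$ and $T$ form a simple-minded collection, and they are the simple objects of a finite-length heart $\mathcal B$; see \cite{KY14}. Since $S[1]$ has no self-extensions, tilting at it gives another finite-length heart $\mathcal B'$ \cite[Section~5]{KQ15}. Its simple objects are $S[2]$ and an object $T'$ with $[T']=[T]-b[S]$ for some integer $b$.

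Let $w=\epsilon e^{i\pi\phi}$, where $\epsilon$ is small and $\phi$ decreases from $1/4$ to $-5/4$. Both $Z(T)$ and $Z(T')$ stay close to $-1$. We can therefore define a point of $\cM_F$ by
\[
 \cP\bigl((\tfrac12,\tfrac32]\bigr)=
 \begin{cases}
 \mathcal B,& -\frac12<\phi\le\frac14,\\[2pt]
 \mathcal B',& -\frac54\le\phi\le-\frac12.
 \end{cases}
\]
This path is continuous at $\phi=-1/2$, by the usual gluing of the chambers of two finite-length hearts related by a simple tilt \cite[Lemma~7.9]{BS15}. Along the path, $S$ is stable of phase $\phi$.

For the standard condition with $w=\epsilon e^{i\pi/4}$, both $S[1]$ and $T$ lie in $\cP((\frac12,\frac32])$. This heart is therefore $\mathcal B$, and the path starts in $U_F$. At the other end we have $y>0$, but $S$ has phase $-5/4$. So the path ends outside $U_F$.

Extend the path at both ends by stretching the imaginary part of the central charge, using the action of $\widetilde{\mathrm{GL}}{}^+_2(\R)$. This preserves $U_F$ and its complement, and it makes $y$ as large as we wish. We obtain $\gamma_i$.

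The closed set $\{y\ge0\}$ is a surface with boundary, and the closure of $U_F$ is open and closed in it. Define $\pi_i$ to be $-1$ on this closure and $1$ on the rest of $\{y\ge0\}$. Extend it to $\cM_F$ by Tietze's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Take $X$ as in Proposition~\ref{prop:construct}. The lattice $\Lambda_f$ has a basis consisting of the class of a point and the classes $[\cO_{\ell_i}(-1)]$. Comparing curve classes and Euler characteristics gives
\[
 [\cO_{C_I}]=2\sum_{i\in I}[\cO_{\ell_i}(-1)].
\]
The locus in $\Stab(\cD_f)$ where all isolated points of fibers have the same phase is open and closed. Using the action of $\C$, normalize this phase to be $1$ and the central charge of a point to be $-1$. The normalized conditions are the tuples $(s_F)\in\prod_F\cM_F$ that satisfy $w_{C_I}=2\sum_{i\in I}w_{\ell_i}$ for all $I$.

By Lemma~\ref{lem:elliptic}, being standard on all the elliptic curves is an open and closed condition. Hence $\C\times\cM$ is a union of components of $\Stab(\cD_f)$, where
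\[
 \cM=\Bigl\{(s_i)\in\prod_{i=1}^m\cM_{\ell_i} : \sum_{i\in I}y(s_i)>0\text{ for every non-face }I\Bigr\}.
\]
Let $\cM^\dagger$ be the component of $\cM$ containing $\prod_iU_{\ell_i}$.

We check that a normalized geometric stability condition is standard on each contracted curve $F$. Let $E\in\cD_F$ be stable of phase in $(0,1]$, and suppose that it is not a skyscraper sheaf. Stability of points and Serre duality give $\Hom(E,\cO_x[j])=0$ for $j\notin\{0,1,2\}$ and all $x$. So $E$ is represented by a complex of vector bundles in degrees $-2,-1,0$ \cite[Proposition~5.4]{BM02}. Its support has codimension at least two, so $E$ is a sheaf by the acyclicity lemma. Thus the heart of $\cD_F$ consists of the coherent sheaves. Line bundles on $F$ of very negative degree then force $y>0$, as required.

Geometric stability conditions exist, and we have just seen that $r$ maps them into $\C\times\cM^\dagger$. By Theorem~\ref{thm:main},
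\[
 \Stab^\dagger(X)=r^{-1}(\C\times\cM^\dagger)
\]
is a single connected component, homotopy equivalent to $\cM^\dagger$. It contains all geometric stability conditions.

Put $\gamma=\prod_i\gamma_i$ and $\pi=\prod_i\pi_i$. If $x\in\cR_K$ and $I$ is a non-face, then $x_i=\pm1$ for some $i\in I$. Hence
\[
 \sum_{i\in I}y(\gamma_i(x_i))>m-(m-1)>0,
\]
and $\gamma$ maps $\cR_K$ into $\cM$. The space $\cR_K$ is connected, since it contains all edges of the cube. As $\gamma(-1,\ldots,-1)$ is standard, the image of $\gamma$ lies in $\cM^\dagger$.

Conversely, let $(s_i)\in\cM$. The set $\{i:y(s_i)<0\}$ is a face of $K$, and it contains $\{i:|\pi_i(s_i)|<1\}$. So $\pi$ maps $\cM$ into $\cR_K$. Each $\pi_i\circ\gamma_i$ is homotopic to the identity relative to the endpoints, and the product of these homotopies preserves $\cR_K$. Thus $\cR_K$ is a homotopy retract of $\cM^\dagger$, and hence of $\Stab^\dagger(X)$.

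For the last assertion, let $J$ be a simplicial complex with vertex set $\{1,\ldots,m-1\}$ that is homotopy equivalent to $Y$. We may assume that $J$ is not a simplex, since otherwise $Y$ is contractible. Let $K$ be the complex whose non-faces are the sets $I\cup\{m\}$, where $I$ is a non-face of $J$. Then
\[
 \cR_K=\bigl([-1,1]^{m-1}\times\{\pm1\}\bigr)\cup\bigl(\cR_J\times[-1,1]\bigr)\simeq\Sigma\cR_J.
\]
The splitting theorem of Bahri--Bendersky--Cohen--Gitler \cite[Theorem~2.21]{BBCG10} gives
\[
 \Sigma\cR_J\simeq\bigvee_{I\notin J}\Sigma^2|J_I|,
\]
where $J_I$ is the full subcomplex on $I$. The summand for $I=\{1,\ldots,m-1\}$ is $\Sigma^2Y$.
\end{proof}

\begin{remark}
We do not determine the full homotopy type of $\Stab^\dagger(X)$ in Theorem~\ref{thm:universal}, and we do not know whether the two suspensions can be removed. The construction needs linear relations among contracted curves. For a surface of maximal Albanese dimension there are none, so it gives no two-dimensional examples. For such a surface, Theorem~\ref{thm:main} reduces the contractibility problem to the finitely many contracted configurations of curves. Finally, Proposition~\ref{prop:flow} holds for every morphism to an abelian variety, and the finiteness hypothesis enters only in Section~\ref{sec:fibers}. It would be interesting to know whether Theorem~\ref{thm:main} holds without it.
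\end{remark}

\end{document}
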